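\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Definition}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}
\newtheorem{Hypothesis}{Hypothesis}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\renewcommand{\O}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\epsilon}
\allowdisplaybreaks

\begin{document}

\title{Existence and non-existence of stochastic flows for quasilinear parabolic SPDE with nonlinear multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether the equation $du=\Delta(|u|^{m-1}u)\,dt+\sigma(u)\,dW$, driven by one Brownian motion, generates a stochastic flow. Here $\sigma$ is smooth, $\sigma(0)=0$, and the first nonlinear term of its Taylor expansion has order $j\geq2$. We prove that the answer is negative if $m\geq 2j+6$, on every smooth bounded domain and on the torus, in any dimension. With probability one the solution map is discontinuous at some initial datum, even from the uniform topology to the topology of distributions. We also prove that if $m<2j-1$, then the bounded nonnegative solutions on the circle form a random dynamical system, which is Lipschitz continuous in $L^1$ on bounded subsets of $L^\infty$.
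\end{abstract}

\section{Introduction}

This paper is about the dependence on the initial datum, for a fixed realization of the noise, of the solutions to
\begin{equation}\label{eq}
\left\{\begin{array}{l}
\partial_t u(t,x)=\text{div}\big(b(u(t,x))\nabla u(t,x)\big)+g(x)\sigma(u(t,x))\,\partial_tW(t),\qquad b(r)=m|r|^{m-1},\\[6pt]
u(0,x)=z(x),\qquad u(t,\cdot)|_{\partial\O}=0.
\end{array}\right.
\end{equation}
Here $m>1$, $W$ is a real Brownian motion and $\O\subset\R^d$ is a smooth bounded domain. We also allow $\O=\T^d$, with no boundary condition. The reader may take $g\equiv1$.

For each fixed $z$ the problem is well understood. On the torus, kinetic solutions of degenerate equations were constructed by Debussche, Hofmanov\'a and Vovelle \cite{DHV} and by Gess and Hofmanov\'a \cite{GH}, and entropy solutions by Dareiotis, Gerencs\'er and Gess \cite{DGG}. The Dirichlet problem was solved by Dareiotis, Gess and Tsatsoulis \cite{DGT} in a weighted $L^1$ space and by Xie \cite{Xie} in $L^1(\O)$. These works rest on a contraction in the mean,
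\begin{equation}\label{contr}
\E\|u^{z}(t)-u^{\tilde z}(t)\|_{L^1}\leq\|z-\tilde z\|_{L^1}.
\end{equation}
For additive noise the expectation can be dropped. Debussche and Vovelle \cite{DV} and Xie \cite{Xie} use this pathwise form to prove uniqueness of the invariant measure.

For multiplicative noise, $u^z$ is defined outside a null set that depends on $z$. It is a long-standing problem to decide when the solutions of an SPDE can be assembled into a \emph{stochastic flow}, that is, into a random continuous map $z\mapsto u^z(t)$ (see \cite{Fl}, \cite{MZZ}, \cite{GS}). The theories of random attractors and invariant manifolds start from such a map. Kolmogorov's criterion, which settles the question in finite dimensions \cite{Ku}, does not apply. For porous medium equations, flows have been constructed for additive noise \cite{BGLR}, for linear multiplicative noise \cite{BR}, \cite{Ge}, \cite{FG2}, and for noise in divergence form \cite{GS}, \cite{FG1}. The classical counterexamples use infinitely many Brownian motions \cite{Sk} or a delay \cite{Mo}. As far as we know, no result in either direction is available for \eqref{eq} with a nonlinear $\sigma$.

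We show that both answers occur. Let $\sigma$ be smooth with $\sigma(0)=0$, and let $j$ be the least integer $j\geq2$ with $\sigma^{(j)}(0)\neq0$. Our main result, Theorem \ref{thm_no}, states that
\[
\text{if } m\geq 2j+6,\ \text{ then \eqref{eq} has no stochastic flow.}
\]
This applies, for instance, to $du=\Delta(u^{10})\,dt+(1-\cos u)\,dW$ with $u\geq0$. Thus \eqref{contr} has no pathwise counterpart, even with a random constant or a random modulus of continuity. Among the real analytic coefficients of this class, only the linear ones can give a flow for all $m$. In the other direction, Theorem \ref{thm_yes} constructs a flow of nonnegative solutions on the circle when $m<2j-1$. This includes $m=2$ for every $\sigma$, and it shows that the factor $2$ in the condition $m\geq 2j+6$ cannot be lowered.

Let us describe the mechanism behind the first result. Take two solutions $u\geq v$ whose free boundaries move at unit speed, a distance of order $\tau$ apart. Add to both initial data a low droplet of width $\tau$. Since the diffusion degenerates, the droplet stays in place until a free boundary reaches it. For a time of order $\tau$ it has been absorbed by $u$ but not by $v$. In $u$ its mass then sits at a greater height, where the nonlinear noise acts on it differently. So the droplet changes $\int(u-v)$ by a centered random variable, and we keep it only when this change is positive. For large $m$, a long row of such choices amplifies $\int(u-v)$ by a negative power of $\tau$ in a short time. Repeating this at larger and larger $\tau$ turns an arbitrarily small difference into one of fixed size. The main difficulty is that a difference in mass does not by itself separate the free boundaries. We handle it with a weighted mass that grows on its own whenever the free boundaries are close.

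The idea of tuning the fine structure of the initial datum to the Brownian increments goes back to Mohammed's example for delay equations \cite{Mo}. We also use the transformation of Doss \cite{Do} and Sussmann \cite{Su}, gradient bounds for the pressure in the manner of Aronson \cite{Ar}, and the travelling wave and waiting time barriers of the deterministic theory \cite{Va}.

{\em Organization of the paper:} Section \ref{sec_ass} fixes the hypotheses and Section \ref{sec_main} states the two theorems. In Section \ref{sec_path} we turn the equation into a random PDE for the pressure. Section \ref{sec_front} describes the free boundary of the solutions we use. Theorem \ref{thm_no} is proved in Section \ref{sec_no} and Theorem \ref{thm_yes} in Section \ref{sec_yes}. Appendix \ref{app} contains the computation behind Lemma \ref{touch}.

\section{Assumptions and notations}\label{sec_ass}

The Brownian motion $W$ is given on a stochastic basis $(\Omega,\F,(\F_t)_{t\geq0},\P)$ satisfying the usual conditions. We write $\E_s$ and $\P_s$ for conditioning on $\F_s$. The letters $c,C$ denote positive constants that may change from line to line.

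\subsection{About the stochastic term}

\begin{Hypothesis}\label{H1}
The function $\sigma$ belongs to $C^\infty(\R)$, its derivatives of order at least one are bounded, and $\sigma(0)=0$. The function $g$ is Lipschitz continuous and equals $1$ on some open ball contained in $\O$.
\end{Hypothesis}

The factor $g$ is there to allow noise that vanishes on $\partial\O$, as required in \cite{Xie}. We set
\[
j:=\inf\{k\geq2:\sigma^{(k)}(0)\neq0\}\in\{2,3,\dots,\infty\},\qquad \tilde\sigma(r):=\sigma(r)-\sigma'(0)r.
\]
If $j<\infty$ we may assume $\sigma^{(j)}(0)>0$, by changing the signs of $\sigma$ and $W$. Then there is $r_0>0$ such that
\begin{equation}\label{sig}
\tilde\sigma(r)-\tilde\sigma(r')\geq c\,r^{j-1}(r-r'),\qquad \tilde\sigma(r)\leq Cr^j,\qquad 0\leq r'\leq r\leq r_0.
\end{equation}

Let $\phi_t$ be the flow of the equation $d\phi_t(r)=\sigma(\phi_t(r))\,dW(t)$, $\phi_0(r)=r$. By \cite[Chapter 4]{Ku}, it consists of smooth increasing diffeomorphisms of $\R$. Moreover, $t\mapsto\phi_t$ is locally $\alpha$-H\"older continuous with values in $C^k_{\rm loc}(\R)$, for all $k$ and all $\alpha<1/2$. The equations for the derivatives of the flow give
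\begin{equation}\label{jet}
\phi_t(0)=0,\qquad \phi_t^{(k)}(0)=0\quad\text{for }2\leq k<j.
\end{equation}

\subsection{About the diffusion term}

We write $\nu:=1/(m-1)$. The \emph{pressure} of a function $u\geq0$ is $\frac m{m-1}u^{m-1}$.

\begin{Hypothesis}\label{H2}
One of the following conditions holds.
\begin{enumerate}[A]
\item\label{weak} (Weak degeneracy). $1<m<2j-1$.
\item\label{strong} (Strong degeneracy). $m\geq2j+6$.
\end{enumerate}
\end{Hypothesis}

\begin{Remark}
Condition \ref{strong} implies that $\nu\leq1/9$ and
\begin{equation}\label{expo}
3\nu+(j-1)\frac{1+2\nu}{m}<\frac12.
\end{equation}
Indeed, the left-hand side decreases in $m$, and for $m=2j+6$ the inequality reduces to $4j^2+22j+22<4j^2+22j+30$.
\end{Remark}

\section{The main result}\label{sec_main}

\subsection{Entropy solutions and stochastic flows}

We use the notion of solution of \cite{DGG}, \cite{DGT}. Put $\mathfrak a(r)=\int_0^r\sqrt{b}$.

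\begin{Definition}[Entropy solution]
A predictable process $u\in L^{m+1}(\Omega\times(0,T)\times\O)$ is an entropy solution of \eqref{eq} if $\mathfrak a(u)\in L^2(\Omega\times(0,T);H^1)$, if $|u|^{m-1}u\in L^2(\Omega\times(0,T);H^1_0)$ in the Dirichlet case, and if for every convex $\beta\in C^2(\R)$ with $\beta''$ compactly supported,
\begin{equation}\label{entropy}
d\beta(u)\leq\Big[\Delta\int_0^u\beta'b-\beta''(u)|\nabla\mathfrak a(u)|^2+\frac12\beta''(u)g^2\sigma(u)^2\Big]dt+\beta'(u)g\,\sigma(u)\,dW
\end{equation}
in the sense of distributions on $[0,T)\times\O$, with initial value $\beta(z)$.
\end{Definition}

Under Hypothesis \ref{H1}, every $\F_0$-measurable $z\in L^{m+1}(\Omega\times\O)$ gives rise to a unique entropy solution $u^z$. See \cite{DGG} for the torus, where \eqref{contr} is also proved for a.e.\ $t$, and \cite[Theorem 3.1]{DGT} for the Dirichlet problem. We take the version of $u^z$ with continuous paths in $\mathcal D'(\O)$.

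\begin{Definition}[Stochastic flow]\label{def_flow}
Let $\mathcal K\subset C(\overline\O)$. Equation \eqref{eq} has a stochastic flow on $\mathcal K$ if, for each $t>0$, the random field $(u^z(t))_{z\in\mathcal K}$ has a modification which is almost surely continuous from the uniform topology to $\mathcal D'(\O)$.
\end{Definition}

This is a very weak requirement. It is implied by the existence of a continuous flow, or of a continuous random dynamical system, on $L^p(\O)$ or on $H^{-1}(\O)$.

\subsection{Statement of the main result}

\begin{thm}\label{thm_no}
Assume Hypotheses \ref{H1} and \ref{H2}\ref{strong}. There exist a compact set $\mathcal K\subset C(\overline\O)$ of nonnegative, compactly supported functions with uniformly Lipschitz pressures, a countable set $\mathcal Z\subset\mathcal K$, a function $\chi\in C_c^\infty(\O)$ and a stopping time $\theta>0$ with the following property. Almost surely, for every $t\in(0,\theta]$ there are sequences $(z_N^+)$ and $(z_N^-)$ in $\mathcal Z$ that converge uniformly to the same limit and satisfy
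\begin{equation}\label{jump}
\liminf_{N\to\infty}\int_\O\big(u^{z_N^+}(t,x)-u^{z_N^-}(t,x)\big)\chi(x)\,dx>0.
\end{equation}
In particular, \eqref{eq} has no stochastic flow on $\mathcal K$.
\end{thm}

The last assertion follows because $\mathcal Z$ is countable, so that \eqref{jump} holds for every modification, and because $\P(\theta\geq t)\to1$ as $t\to0$.

\begin{Remark}
Let $u_n^z(t)$ be any approximation that is almost surely continuous in $z$, such as a Wong--Zakai or splitting scheme. By Theorem \ref{thm_no}, for small $t$ the quantity $\sup_{z\in\mathcal Z}|\int(u_n^z(t)-u^z(t))\chi|$ cannot tend to zero in probability.
\end{Remark}

In the next statement $\Omega$ is the Wiener space, $\omega^s:=\omega(s+\cdot)-\omega(s)$, and $L^\infty_+$ is the set of bounded nonnegative functions.

\begin{thm}\label{thm_yes}
Let $\O=\T^1$ and $g\equiv1$, and assume Hypotheses \ref{H1} and \ref{H2}\ref{weak}. There are maps $\varphi(t,\omega):L^\infty_+\to L^\infty_+$ such that $\varphi(\cdot)z$ is the entropy solution for every $z\in L_+^\infty$. Outside a single null set, they satisfy $\varphi(t+s,\omega)=\varphi(t,\omega^s)\circ\varphi(s,\omega)$ for all $s,t\geq0$, and for all $T,M>0$
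\begin{equation}\label{lip}
\sup_{t\in[0,T]}\|\varphi(t,\omega)z-\varphi(t,\omega)\tilde z\|_{L^1}\leq C(\omega,T,M)\,\|z-\tilde z\|_{L^1},\qquad 0\leq z,\tilde z\leq M.
\end{equation}
\end{thm}

\begin{Remark}
We do not settle the range $2j-1\leq m<2j+6$. We also do not know whether Theorem \ref{thm_yes} holds for sign-changing data or for $d\geq2$.
\end{Remark}

\section{Pathwise estimates for the pressure}\label{sec_path}

Let $\varrho$ be a smooth positive periodic function on $\R$, and consider
\begin{equation}\label{1d}
du=\varrho(x)(u^m)_{xx}\,dt+\sigma(u)\,dW.
\end{equation}
The substitution $u=\phi_t(w)$ leads to the random PDE
\begin{equation}\label{DS}
\phi_t'(w)\,w_t=\varrho(x)\big(\phi_t(w)^m\big)_{xx},\qquad w(0)=z.
\end{equation}
Let $z$ be smooth, periodic and strictly positive. Constants solve \eqref{DS}. On the range $[\min z,\max z]$ the equation is uniformly parabolic, locally in time, with coefficients that are smooth in $(x,w)$ and H\"older continuous in $t$. By \cite[Chapter V]{LSU} and Schauder estimates it has a unique global classical solution. This solution is smooth in $x$, stays in $[\min z,\max z]$ and is monotone in $z$. It is adapted by uniqueness. By the It\^o--Wentzell formula, $u=\phi_t(w)$ solves \eqref{1d} pointwise.

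Let $q=\frac m{m-1}w^{m-1}$. Put $R=\phi_t(w)/w$ and $\pi=R^{m-2}\phi_t'(w)$, and define
\[
A(t,w):=R^{m-1},\qquad B(t,w):=\pi+A\,w\,\pi_w/\pi .
\]
The pressure of $u$ is $Aq$, and its derivative with respect to $q$ is $\pi$. Since $(m-1)q\,\partial_q=w\,\partial_w$, equation \eqref{DS} becomes
\begin{equation}\label{q}
q_t=\varrho\,\big[(m-1)A\,q\,q_{xx}+B\,q_x^2\big].
\end{equation}
The functions $A$ and $B$ are smooth in $w\geq0$, and their $w$-derivatives are continuous in $(t,w)$. They satisfy
\begin{equation}\label{AB}
A(0,\cdot)=B(0,\cdot)=1,\qquad A(t,0)=B(t,0).
\end{equation}

All our gradient bounds come from the following identity, proved in Appendix \ref{app}.

\begin{lem}\label{touch}
Let $G(t,x,w)$ be smooth with $G_{xw}=0$. Set $Z=q_x+G(t,x,w)$, $S=AwG_w+BG$ and $\mathsf a=(m-1)Aq$. At any point where $Z=Z_x=0$,
\begin{equation}\label{Z}
Z_t-\varrho\,\mathsf aZ_{xx}=G_t-\frac{\varrho\,G^2S_w}{m\,w^{m-2}}+\varrho\Big[\big((m-1)A+wA_w+2B\big)GG_x-\mathsf aG_{xx}\Big]+\varrho'\big[GS-\mathsf aG_x\big].
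\end{equation}
\end{lem}

In the rest of this section we work on a time interval on which $\varrho A$ and $\varrho B$ take values in $[1-\e,1+\e]$, where $\e\leq1/10$. A smooth function $\Theta$ on a rectangle is an \emph{upper barrier} if
\[
\Theta_t>(m-1)\alpha_1\Theta\,\Theta_{xx}+\alpha_2\Theta_x^2\quad\text{for all }\alpha_1,\alpha_2\in[1-\e,1+\e],\ \text{ wherever }\Theta>0.
\]
If in addition $q<\Theta$ on the parabolic boundary, then there can be no first contact point, so $q\leq\Theta$. \emph{Lower barriers} are defined by the opposite differential inequality, again where $\Theta>0$, and give lower bounds. Both comparison statements remain true when $q$ is a uniform limit of classical solutions.

\begin{lem}\label{time}
If $|q_x|\leq\Lambda$ on $[s,t]\times\R$, then
\[
|q(t,x_0)-q(s,x_0)|\leq C_m\Big(\Lambda\sqrt{q(s,x_0)(t-s)}+\Lambda^2(t-s)\Big),\qquad x_0\in\R.
\]
\end{lem}

\begin{proof}
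By parabolic scaling take $\Lambda=1$. Let $q_0=q(s,x_0)$ and $r>0$, and compare $q(t',x)$, $t'\in[s,t]$, with
\[
q_0\pm\Big(r+\frac{(x-x_0)^2}{r}+r\,\frac{t'-s}{t-s}\Big).
\]
At a first contact point the gradient bound forces $|x-x_0|\leq r/2$, so $q\leq q_0+3r$ there. Then \eqref{q} gives $r/(t-s)\leq C(q_0/r+1)$. This is false if $r$ is a large multiple of $\sqrt{q_0(t-s)}+(t-s)$.
\end{proof}

\section{The free boundary in the strongly degenerate case}\label{sec_front}

Hypotheses \ref{H1} and \ref{H2}\ref{strong} are in force in this section and the next.

\subsection{Choice of parameters}

For small $\kappa,\tau>0$ define $\gamma=1-(1+\kappa)\nu$ and
\[
\delta=\tau^{2+\kappa},\quad L=\tau^{2\kappa},\quad h=\big(\tfrac{m-1}m\tau^{2+2\kappa}\big)^\nu,\quad\mu=\tau^{1+(2+2\kappa)\nu},\quad H=(\tau^\kappa\mu)^{1/m}.
\]
A droplet will have width $\tau$, height of order $h$ and mass of order $\mu$. After absorption, its mass will be lifted above the height $H$. The free boundary will be tracked at the pressure level $\delta$. We fix $\kappa\in(0,1/10)$ so small that, as $\tau\to0$,
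\begin{equation}\label{key}
\tau^\gamma/L=o\big(\tau^{4\kappa-1/2}H^{j-1}\mu\big),\qquad h=o(H).
\end{equation}
This is possible: at $\kappa=0$ the first relation is \eqref{expo}, and the second is $2\nu>(1+2\nu)/m$. Using $\mu\leq\tau$ and $\nu<1/2$, we then also have
\begin{equation}\label{small}
\tau^\gamma/L=o(\sqrt\tau),\qquad \sqrt\tau=o(H^{j-1}),\qquad H^m+\delta^{1/2+\nu}=o(\mu).
\end{equation}
Set $\e=\kappa/100$. From now on $\tau$ is assumed small, and constants do not depend on it.

\subsection{Radial solutions}

We may assume that $g=1$ on the ball of radius $2r_*$ about the origin. We replace the radius $r$ by the harmonic coordinate $x=\int_{r_*}^r(r_*/r')^{d-1}dr'$, and \emph{$x$ denotes this coordinate until the end of Section \ref{sec_no}}. On radial functions $\Delta=\varrho(x)\partial_x^2$, with $\varrho=(r_*/r)^{2d-2}$, so \eqref{eq} takes the form \eqref{1d}. Lebesgue measure is a constant multiple of $d\lambda:=dx/\varrho$.

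Fix $\rho\in(0,1/4)$ so small that $[-3\rho,3\rho]$ corresponds to an annulus inside the ball, that $|\varrho-1|\leq\e/4$ there, and that $q\leq3\rho$ implies $w\leq\min(1,r_0/2)$. Extend $\varrho$ from this interval to a smooth $2$-periodic function with $|\varrho-1|\leq\e/2$. Let
\[
\theta:=t_0\wedge\inf\Big\{t\geq0:\|A(t,\cdot)-1\|_{C^2([0,1])}+\|B(t,\cdot)-1\|_{C^2([0,1])}\geq\e/10\Big\}.
\]
The constant $t_0\in(0,\rho/20)$ will be decreased finitely many times, independently of $\tau$. By \eqref{AB}, $\theta>0$ almost surely.

Let $\mathcal P$ be the set of nonnegative $1$-Lipschitz functions supported in $[-9\rho/4,\rho/2]$. Let $\mathcal K$ be the set of radial functions with pressure in $\mathcal P$; it is compact. For $p\in\mathcal P$ we write $u^p$ for the entropy solution with initial pressure $p$.

To approximate it, mollify the periodic extension of $p$ with a kernel of radius $4^{-i}$ and add $2\cdot4^{-i}$.This gives smooth positive pressures $p_i\downarrow p$. Let $q_i,w_i,u_i$ be the corresponding classical solutions. They decrease to adapted limits $q,w,u$, which we regard as functions on $[-1,1]$. On $[0,\theta]$ we have $q\leq3\rho$, $u\leq r_0$ and $cq^\nu\leq u\leq Cq^\nu$.

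\begin{lem}\label{basic}
Let $p\in\mathcal P$. Almost surely, the following hold on $[0,\theta]$.
\begin{enumerate}[(a)]
\item $q_i\to q$ uniformly, $|\partial_xq_i|\leq1+3\e$, and $|q(t,x)-q(s,x)|\leq C\sqrt{t_0}$.
\item If $p=0$ on $[x_0-r,x_0+r]$ and $q\leq r^2$ on $[0,t]\times\{x_0\pm r\}$, then $q=0$ on $[0,t]\times\{x_0\}$. In particular, $q(t,\cdot)$ is supported in $[-5\rho/2,3\rho/4]$.
\item $u^p=u$, so that $u^p$ is monotone in $p$. If $\psi(t,x)$ is $\F_s$-measurable and Lipschitz, and $\psi_{xx}(t,\cdot)$ is a measure of bounded mass, then for $t\in[s,\theta]$
\begin{equation}\label{weakform}
d\int u\psi\,d\lambda=\Big[\int u\,\psi_t\,d\lambda+\int u^m\psi_{xx}(dx)\Big]dt+\Big[\int\sigma(u)\psi\,d\lambda\Big]dW.
\end{equation}
\item Let $p,p'\in\mathcal P$ have disjoint supports. If $u^pu^{p'}=0$ on $[0,t]$, then $u^{p+p'}=u^p+u^{p'}$ on $[0,t]$.
\end{enumerate}
\end{lem}

\begin{proof}
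(a) Apply Lemma \ref{touch} to $q_i$ with $G=1+2\e-\e w+Kt$, where $Kt_0\leq\e$. Here $S=-\e w(A+B)+(1+2\e+Kt)B$, and $S_w<0$ by the definition of $\theta$. Initially $Z>0$. At a first zero of $Z$, the left-hand side of \eqref{Z} is nonpositive and the right-hand side is at least $K-C$. Choosing first $K>C$ and then $t_0$, we get $-\partial_xq_i\leq1+3\e$. The opposite bound follows by reflection. Lemma \ref{time} now gives equicontinuity in time, and the other claims follow.

(b) For $\eta>0$, the function $(\eta+(x-x_0)^2)e^{5(m+1)t}$ is an upper barrier as long as $e^{5(m+1)t}\leq2$. Let $\eta\to0$. For the last claim, take $r=\rho/4$ and $t_0$ so small that $C\sqrt{t_0}\leq r^2$.

(c) By It\^o's formula, $u_i$ satisfies \eqref{entropy} with equality in the annulus. It\^o's formula for $\int u_i^2d\lambda$ shows that $\partial_x\mathfrak a(u_i)$ is bounded in $L^2$ in all variables. We pass to the limit, using uniform convergence and weak lower semicontinuity. By (b), $u$ vanishes near the boundary of the annulus. Since $\sigma(0)=0$, its extension by zero satisfies \eqref{entropy} in $\O$ up to time $\theta$. Continue it after $\theta$ by the entropy solution with datum $u(\theta)$ and noise $W(\theta+\cdot)-W(\theta)$. The result is an entropy solution, and it equals $u^p$ by uniqueness. Finally, \eqref{weakform} holds for $u_i$, with $\psi$ cut off outside the support of $u$, and passes to the limit.

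(d) Let $\theta'$ be the minimum of $\theta$ and $\inf\{t:\int u^pu^{p'}d\lambda>0\}$. On $[0,\theta']$ we have $u^{p+p'}\geq\max(u^p,u^{p'})=u^p+u^{p'}$. By \eqref{weakform}, the process $\int(u^{p+p'}-u^p-u^{p'})d\lambda$, stopped at $\theta'$, is a nonnegative martingale starting from zero. Hence it vanishes.
\end{proof}

\subsection{Droplets and fronts}

A \emph{droplet of size $\tau$} is a pressure of the form
\[
\mathfrak d(x)=\tau^{2\kappa}\big(\tau^2/4-(x-x_c)^2\big)_+,\qquad x_c\in\tau(\mathbb Z+\tfrac12).
\]
For $a\in[0,\rho/4]$ let $\mathfrak t_a(x)=(\rho+a-|x+\rho|)_+$. We call a pressure \emph{$\tau$-admissible} if it is the sum of some $\mathfrak t_a$ and of finitely many droplets of size at most $\tau$, with disjoint supports contained in $(a,\rho/2)$. Its \emph{front} is
\[
y(t):=\sup\{x\in[-\rho/2,\rho]:q(t,x)\geq\delta\}.
\]
By Lemma \ref{basic}, $-3\rho/8\leq y\leq3\rho/4$ on $[0,\theta]$ if $t_0$ is small. The constants in the next lemma do not depend on the number or position of the droplets.

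\begin{lem}\label{front}
Let $p$ be $\tau$-admissible. Almost surely, for $0\leq s\leq t\leq\theta$,
\begin{gather}
(1-4\e)(y(t)-x)\leq q(t,x)-\delta\leq(1+3\e)(y(t)-x),\qquad -\rho/2\leq x\leq y(t),\label{cone}\\
\tfrac45(t-s)-2\delta\leq y(t)-y(s)\leq(1+8\e)(t-s)+C\delta.\label{speed}
\end{gather}
Moreover, if $x_1\geq y(t)+2\delta$ and $p=0$ on $[x_1,\infty)$, then
\begin{equation}\label{supp}
q(s,x)=0\qquad\text{for }s\leq t,\ x\geq x_1+\sqrt\delta.
\end{equation}
\end{lem}

\begin{proof}
Fix a smooth $2$-periodic $\zeta$ with values in $[0,3]$, equal to $3$ on $[-3\rho,-3\rho/4]$ and to $0$ on $[-\rho/2,\rho]$. For large $i$, apply Lemma \ref{touch} to $q_i$ with
\[
G=1-2\e+\e w-\frac{3h}w-\zeta(x)-Kt,\qquad Kt_0\leq\e.
\]
Initially $Z<0$. Indeed, on $[-3\rho/4,a-4^{-i}]$ we have $p_i'=-1$ and $G<1$. Elsewhere either $\zeta=3$ or $w\leq h$, so that $G\leq-2$. Next,
\[
S=\e w(A+B)+3h\,\frac{A-B}w+(1-2\e-\zeta-Kt)B.
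\]
Because $A(t,0)=B(t,0)$, we have $|\partial_w((A-B)/w)|\leq\e/20$, and therefore $S_w>0$. At a first zero of $Z$ we have $|G|=|\partial_xq_i|\leq2$, so $3h/w\leq3$ and $|S|\leq C$. There the left-hand side of \eqref{Z} is nonnegative and the right-hand side is at most $C-K$. With $K>C$ we conclude that $Z<0$ up to time $\theta$.

Where $q_i\geq\delta/2$ we have $3h/w\leq C\tau^{\kappa\nu}\leq\e$. Hence $-q_x\geq1-4\e$ a.e.\ on $[-\rho/2,\rho]\cap\{q>\delta/2\}$. Together with Lemma \ref{basic}(a), this gives \eqref{cone}.

To prove \eqref{speed} we use barriers on $[s,\theta]\times[-\rho/2,\rho]$. The function $\frac9{10}\big(y(s)+\frac45(t-s)-x\big)$ is a lower barrier. It lies below $q$ at time $s$ by \eqref{cone}, and it is negative at $x=\rho$. At $x=-\rho/2$ the gap at time $s$ is at least $c\rho$, and it stays positive for small $t_0$ by Lemma \ref{basic}(a). This gives the lower bound.

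For the upper bound, let $F$ be the increasing solution on $\R$ of
\[
F'=(1+6\e)\big(1-(\delta/F)^\nu\big),\qquad F(0)=\e^{1-m}\delta.
\]
Then $F>\delta$, $F''>0$ and $(m-1)FF''+F'^2=(1+6\e)F'$. Hence $F(y(s)+(1+8\e)(t-s)-x)$ is an upper barrier. Since $F'\geq1+4\e$ on $[0,\infty)$, it lies above $q$ on the parabolic boundary, for the same reasons as before. Thus $q(t,x)\leq F(0)$ at $x=y(s)+(1+8\e)(t-s)$, and \eqref{cone} gives $y(t)\leq x+2F(0)$.

Finally, under the last assumption, \eqref{speed} shows that $q(s,x)\leq\delta$ for $s\leq t$ and $x\geq x_1$. So \eqref{supp} follows from Lemma \ref{basic}(b) with $r=\sqrt\delta$.
\end{proof}

\begin{lem}\label{drop}
Let $\mathfrak d\in\mathcal P$ be a droplet of size $\tau$ and $U=u^{\mathfrak d}$. On $[0,\theta]$, the associated $q$ is smaller than $\delta$, we have $U\leq2h$, the support of $U$ lies within $\sqrt\delta$ of that of $\mathfrak d$, and $c\mu\leq\int U\,d\lambda\leq C\mu$.
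\end{lem}

\begin{proof}
The upper bounds follow from the maximum principle and Lemma \ref{basic}(b). For the lower bound use the lower barrier $e^{-t}\tau^{2\kappa}(\tau^2/5-(x-x_c)^2)$.
\end{proof}

\section{Non-existence of the stochastic flow}\label{sec_no}

\subsection{One step of the amplification}

A \emph{pair} consists of two $\tau$-admissible pressures $p^+=\mathfrak t_a+\sum\mathfrak d_k$ and $p^-=\mathfrak t_0+\sum\mathfrak d_k$ with the same droplets. Write $u=u^{p^+}\geq v=u^{p^-}$, and let $y_u\geq y_v$ be the fronts. With $D_0=\tau/\e$, define
\[
\Psi(D)=\begin{cases}1,&D\leq D_0,\\ \big(1-L^{-\gamma}(D^\gamma-D_0^\gamma)\big)_+,&D>D_0,\end{cases}
\qquad Y(t)=\int(u-v)(t,x)\,\Psi(y_v(t)-x)\,d\lambda.
\]
The function $\Psi$ is nonincreasing and vanishes for $D\geq2L$. We say that the pair is \emph{clear} at time $s$ if $p^+=0$ on $[y_u(s)+\tau/2,\infty)$.

\begin{prop}\label{step}
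Fix a deterministic pair and a time $s$, and put $s'=s+6\tau$. Consider the event, which belongs to $\F_s$, that $s<\theta$, the pair is clear at time $s$, and
\begin{equation}\label{range}
\tau^{1-\kappa}\leq Y(s)\leq\tau^{1-3\kappa}.
\end{equation}
On this event one can choose, in an $\F_{s'}$-measurable way, a new pair and a random variable $\xi$ with the following properties. The new pair is obtained by adding at most one droplet of size $\tau$. On $\{\theta>s'\}$ it is clear at time $s'$, and its weighted mass satisfies $Y^{\rm new}(s')\geq(1+\xi)Y(s)$. Finally,
\begin{equation}\label{xi}
\E_s\xi\geq c\,\tau/L,\qquad \E_s\xi^2\leq C\tau.
\end{equation}
\end{prop}

\begin{proof}
All processes are stopped at $\theta$. Let $\ell=y_u(s)-y_v(s)$ and, for $t\in[s,s']$,
\[
D(t,x)=y_v(s)+(1+9\e)(t-s)-x,\qquad\psi=\Psi(D),\qquad \bar Y(t)=\int(u-v)\psi\,d\lambda.
\]
Then $\bar Y(s)=Y(s)$. On $\{\theta>s'\}$, \eqref{speed} gives
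\begin{equation}\label{reset}
\Psi(y_v(s')-x)\geq\psi(s',x).
\end{equation}

\smallskip
{\em Step 1: Evolution without a new droplet.}
By \eqref{weakform}, $d\bar Y=\Gamma\,dt+\varsigma\bar Y\,dW$, where $|\varsigma|\leq\|\sigma'\|_\infty$ and
\[
\Gamma=(1+9\e)\int(u-v)\Psi'(D)\,d\lambda+\int(u^m-v^m)\,\psi_{xx}(dx).
\]
Consider first the region where $D>D_0$ and $\psi>0$. There $y_v(t)-x\geq D-7\tau\geq(1-7\e)D$. By convexity and \eqref{cone},
\[
\varrho\,(u^m-v^m)\geq\varrho\,mv^{m-1}(u-v)\geq(m-1)(1-12\e)\,D\,(u-v).
\]
Since $(m-1)(1-\gamma)=1+\kappa$, the integrand of $\Gamma$ with respect to $\lambda$ is at least
\[
\gamma L^{-\gamma}D^{\gamma-1}\big[(1+\kappa)(1-12\e)-(1+9\e)\big](u-v)\geq\frac{c_1}L(u-v)\psi
\]
in this region, for some $c_1>0$. The corner of $\Psi$ at the end of its support is convex and contributes a nonnegative term.

On $\{D\leq D_0\}$, Lemma \ref{front} shows that $u\leq C(\ell+\tau)^\nu$ and that the support of $u$ has length at most $C(\ell+\tau)$. Hence $\int_{\{D\leq D_0\}}(u-v)d\lambda\leq C(\ell+\tau)^{1+\nu}$. The concave corner of $\Psi$ at $D_0$ has size at most $C\tau^{\gamma-1}/L$, and $u^m\leq C(\ell+\tau)^{1+\nu}$ there. Altogether,
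\[
\Gamma\geq\frac{c_1}L\bar Y-\mathcal L,\qquad\mathcal L:=\frac CL\,\tau^{\gamma-1}(\ell+\tau)^{1+\nu}.
\]
Let $\mathcal E$ be the stochastic exponential of $\int_s^{\cdot\wedge\theta}\varsigma\,dW$. By variation of constants, $\bar Y(s')\geq(1+\xi_0)Y(s)$ on $\{\theta>s'\}$, where
\[
\xi_0=e^{6c_1\tau/L}\mathcal E_{s'}-1-\frac{2\mathcal L}{Y(s)}\int_s^{s'}\frac{\mathcal E_{s'}}{\mathcal E_t}\,dt.
\]
Since $\tau/L=o(\sqrt\tau)$,
\begin{equation}\label{xi0}
\E_s\xi_0\geq\frac{6c_1\tau}L-\frac{12\tau\mathcal L}{Y(s)},\qquad\E_s\xi_0^2\leq C\tau+C\Big(\frac{\tau\mathcal L}{Y(s)}\Big)^2.
\end{equation}

Suppose that $\ell\leq10\tau$. Then \eqref{range} gives $\mathcal L/Y(s)\leq C\tau^{\kappa(1-\nu)}/L=o(1/L)$. We add no droplet and take $\xi=\xi_0$. The pair stays clear by \eqref{speed}, and the claim follows from \eqref{reset} and \eqref{xi0}.

From now on let $\ell>10\tau$. On $[y_v(s),y_u(s)]$ we have $\psi(s)=1$, $u(s)\geq c(y_u(s)-x)^\nu$ and $v(s)\leq C\delta^\nu$. Therefore $Y(s)\geq c\,\ell^{1+\nu}$, and
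\begin{equation}\label{loss}
\tau\mathcal L/Y(s)\leq C\tau^\gamma/L.
\end{equation}
A droplet will make up for this loss.

\smallskip
{\em Step 2: The effect of a droplet.}
Let $\mathfrak d$ be the leftmost droplet of size $\tau$ supported in $[y_u(s)+\tau,y_u(s)+3\tau]$, and let $x_c$ be its center. It is $\F_s$-measurable and takes finitely many values. By \eqref{speed} and clearness, $p^\pm+\mathfrak d$ is again a pair. Set
\[
\hat u=u^{p^++\mathfrak d},\qquad\hat v=u^{p^-+\mathfrak d},\qquad U=u^{\mathfrak d},\qquad f=\hat u-u\geq0.
\]
These processes are adapted on $[s,s']$.

Apply \eqref{supp} with $x_1=y_u(s)+\tau/2$, together with Lemma \ref{drop}. The support of $U$ is disjoint from that of $u$ on $[0,s]$. Because $\ell>10\tau$, it is disjoint from that of $v$ on all of $[0,s']$. By Lemma \ref{basic}(d),
\[
f(s)=U(s),\qquad \hat v=v+U\quad\text{on }[0,s'].
\]
In particular $y_{\hat u}(s)=y_u(s)$ and $y_{\hat v}=y_v$. Also $\psi=1$ on the support of $U$. Hence
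\begin{equation}\label{change}
\int(\hat u-\hat v)\psi\,d\lambda=\bar Y+X-J,\qquad X:=\int(f-U)\,d\lambda,\quad J:=\int f(1-\psi)\,d\lambda.
\end{equation}
The process $X$ is a martingale with $X(s)=0$ and $dX=Q\,dW$, where
\[
Q=\sigma'(0)X+\int\big(\tilde\sigma(\hat u)-\tilde\sigma(u)\big)d\lambda-\int\tilde\sigma(U)\,d\lambda.
\]
Both $\int f\,d\lambda$ and $\int U\,d\lambda$ are stochastic exponentials with bounded integrands and start below $C\mu$. Therefore
\begin{equation}\label{X2}
\E_sX(t)^2\leq C\mu^2\tau,\qquad t\in[s,s'].
\end{equation}

The mass of $f$ stays close to $x_c$. Indeed, Lemma \ref{front} gives
\[
\hat u^m-u^m\leq m\hat u^{m-1}f\leq C(|x-x_c|+\tau)f\leq C\big(\tau^{-1}(x-x_c)^2+\tau\big)f.
\]
Testing with $(x-x_c)^2$ and using Gronwall's lemma, we obtain
\begin{equation}\label{second}
\E_s\int f(t)(x-x_c)^2d\lambda\leq C\mu\tau^2,\qquad t\in[s,s'].
\end{equation}
Since $1-\psi\leq(|x-x_c|/L)^\gamma$ and $\mu\leq Y(s)$, H\"older's inequality yields
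\begin{equation}\label{J}
\E_sJ(s')\leq CY(s)\,\tau^\gamma/L.
\end{equation}

\smallskip
{\em Step 3: If $\P_s(\theta>s')\geq1/2$, then}
\begin{equation}\label{gain}
\E_s|X(s')|\geq c\,\tau^{1/2+\kappa}H^{j-1}\mu.
\end{equation}
Let $s+5\tau\leq t\leq s'\wedge\theta$. By \eqref{speed}, $y_{\hat u}(t)\geq y_u(s)+3\tau$, so the front of $\hat u$ has passed every droplet. Use \eqref{cone} behind the front and \eqref{supp} ahead of it. With \eqref{small}, this gives
\[
\int_{\{x\geq-\rho/2,\ \hat u<H\}}\hat u\,d\lambda\leq C\big(H^m+\delta^{1/2+\nu}\big)=o(\mu).
\]
Write $J'=\int_{\{x<-\rho/2\}}f\,d\lambda$. Since $f\leq\hat u$ and $\int f\,d\lambda\geq c\mu-|X|$, we get
\[
\int_{\{\hat u\geq H\}}f\,d\lambda\geq c\mu-|X|-J'.
\]
By \eqref{sig} and Lemma \ref{drop}, $\int\tilde\sigma(U)d\lambda\leq Ch^{j-1}\mu=o(H^{j-1}\mu)$. Using \eqref{sig} again, we find
\[
Q\geq cH^{j-1}\mu-C|X|-CJ'.
\]
By \eqref{X2}, \eqref{second} and \eqref{small}, the last two terms have conditional mean $O(\mu\sqrt\tau)=o(H^{j-1}\mu)$. So, with $V=W(s')-W(s+5\tau)$,
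\[
\E_s[X(s')V]=\E_s\int_{s+5\tau}^{s'}\mathbf 1_{t<\theta}\,Q\,dt\geq c\,\tau H^{j-1}\mu.
\]
On the other hand,
\[
\E_s[X(s')V]\leq\tau^{1/2-\kappa}\,\E_s|X(s')|+\big(\E_sX(s')^2\big)^{1/2}\big(\E V^2\mathbf 1_{|V|>\tau^{1/2-\kappa}}\big)^{1/2}.
\]
The last factor is smaller than any power of $\tau$. This proves \eqref{gain}.

\smallskip
{\em Step 4: The choice.}
We add $\mathfrak d$ exactly when $\theta>s'$ and $X(s')>J(s')$, and we set
\[
\xi=\xi_0+\frac{(X(s')-J(s'))_+}{Y(s)}+\sqrt\tau\,\mathbf 1_{\theta\leq s'}.
\]
On $\{\theta>s'\}$ the new pair is clear at time $s'$ by \eqref{speed}. It satisfies $Y^{\rm new}(s')\geq(1+\xi)Y(s)$ by \eqref{reset} and \eqref{change}. The bound on $\E_s\xi^2$ follows from \eqref{xi0}, \eqref{loss}, \eqref{X2} and \eqref{small}.

For the mean, by \eqref{xi0} and \eqref{loss} it is enough to show that $\E_s(\xi-\xi_0)$ exceeds any fixed multiple of $\tau^\gamma/L$ when $\tau$ is small. If $\P_s(\theta>s')<1/2$, the last term of $\xi$ does this, by \eqref{small}. Otherwise, $X(s')$ has conditional mean zero, so \eqref{gain}, \eqref{J} and \eqref{range} give
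\[
\frac{\E_s(X(s')-J(s'))_+}{Y(s)}\geq\frac{\frac12\E_s|X(s')|-\E_sJ(s')}{Y(s)}\geq c\,\tau^{4\kappa-1/2}H^{j-1}\mu-C\tau^\gamma/L.
\]
We conclude by \eqref{key}.
\end{proof}

The initial data selected in this way depend on the future of $W$. Stochastic calculus, however, was applied only to solutions whose data are known at the start of the step.

\subsection{Proof of Theorem \ref{thm_no}}

Fix a small $\tau_1$, and define $\tau_n$ by $\tau_{n+1}^{1-3\kappa}=\tau_n^{1-2\kappa}$. Then $\tau_{n+1}\leq\tau_n/2$ and
\[
T_n:=12\sum_{k\geq n}\tau_k^\kappa\leq C\tau_n^\kappa.
\]
For each $N$ we run a procedure with stages $n=N,N-1,\dots,1$. In stage $n$ we use $\tau=\tau_n$ in all the definitions above.

\smallskip
{\em Step 1: One stage.}
Suppose that stage $n$ starts with a clear pair for which $Y\geq\tau^{1-2\kappa}$. We apply Proposition \ref{step} repeatedly, at most $\lceil\tau^{\kappa-1}\rceil$ times. We stop as soon as time $\theta$ is reached, or $Y\geq\tau^{1-3\kappa}$, or $Y<\tau^{1-\kappa}$. The stage \emph{fails} if it ends before $\theta$ with $Y<\tau^{1-3\kappa}$. The whole procedure halts at a failure or at $\theta$.

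Each step starts at a stopping time with finitely many values. The current pair is known at that time and also takes finitely many values. Proposition \ref{step} therefore applies separately on each value.

Let $Y_k$ be the value of $Y$ after $k$ steps, and let $\xi_k$ be the variable of the $k$-th step, with $\xi_k=0$ after the stage has ended. Let $\bar\xi_k$ be its conditional mean at the start of that step. By \eqref{xi}, $\E\sum_k\xi_k^2\leq C\tau^\kappa$. By the inequalities of Doob and Markov, outside an event of probability $C\tau^\kappa$,
\[
\max_k\Big|\sum_{i\leq k}(\xi_i-\bar\xi_i)\Big|\leq\frac12,\qquad\sum_k\xi_k^2\leq\frac14.
\]
Since $\log(1+\xi)\geq\xi-\xi^2$ for $|\xi|\leq1/2$, we then have
\[
\log(Y_k/Y_0)\geq c\,k\tau^{1-2\kappa}-1
\]
for every step completed before $\theta$. Thus $Y_k$ stays above $\tau^{1-\kappa}$. After $\lceil\tau^{\kappa-1}\rceil$ steps the right-hand side would be at least $c\tau^{-\kappa}-1$, which exceeds $\log\tau^{-\kappa}$. So the stage fails with probability at most $C\tau^\kappa$. It lasts less than $12\tau^\kappa$.

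\smallskip
{\em Step 2: Joining the stages.}
Stage $N$ starts at time $0$ with $p^+=\mathfrak t_{a_N}$ and $p^-=\mathfrak t_0$, where $a_N=\tau_N^{1/2}$. This pair is clear, and $Y(0)\geq c\,a_N^{1+\nu}\geq\tau_N^{1-2\kappa}$.

If stage $n+1$ ends before $\theta$ without failing, stage $n$ starts at once with the same pair, which is $\tau_n$-admissible. Replacing $\tau_{n+1}$ by $\tau_n$ increases $\delta$, $D_0$ and $L$. The front $y_v$ moves to the left and $\Psi$ increases, so $Y$ does not decrease. Hence $Y\geq\tau_{n+1}^{1-3\kappa}=\tau_n^{1-2\kappa}$. By \eqref{cone}, $y_u$ moves by at most $2\tau_n^{2+\kappa}\leq\tau_n/4$, so the pair is still clear.

\smallskip
{\em Step 3: Conclusion.}
Let $\mathcal Z\subset\mathcal K$ be the set of all data that can occur, for all $N$. It is countable.

Fix $n\leq N$. Outside an event of probability $C\tau_n^\kappa$, either $\theta<T_n$, or stage $n$ ends at a time $s_*<T_n$ with a pair such that
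\[
\int(u-v)(s_*)\,d\lambda\geq Y(s_*)\geq\tau_n^{1-3\kappa}.
\]
Keep this pair fixed. On $[s_*,\theta]$, the mass $\int(u-v)d\lambda$ is its value at $s_*$ times a stochastic exponential with bounded integrand. By the maximal inequality for the reciprocal of that exponential, the mass falls below $\tau_n$ with probability at most $C\tau_n^{3\kappa}$.

Let $E_{N,n}$ be the event that some pair from $\mathcal Z$ with $a=a_N$ satisfies
\[
\int(u-v)(t)\,d\lambda\geq\tau_n\qquad\text{whenever }T_n\leq t\leq\theta.
\]
We have shown that $\P(E_{N,n})\geq1-C\tau_n^\kappa$ for all $N\geq n$. The same bound therefore holds for $\limsup_NE_{N,n}$. By the Borel--Cantelli lemma, almost surely, for all large $n$ the event $E_{N,n}$ occurs for infinitely many $N$.

Given $t\in(0,\theta]$, choose such an $n$ with $T_n\leq t$. We obtain infinitely many pairs $(z_N^+,z_N^-)$ whose solutions differ in mass by at least $\tau_n$ at time $t$. Their initial pressures differ by at most $a_N\to0$. Since $\mathcal K$ is compact, along a subsequence $z_N^+$ and $z_N^-$ converge uniformly to the same limit. Taking $\chi=1$ on the annulus, we obtain \eqref{jump}. \qed

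\begin{Remark}
The solutions $u^{z_N^\pm}$ are equicontinuous on $[0,\theta]$, and each comes from a uniform limit of classical solutions of \eqref{DS}. Along a further subsequence they converge to two different continuous functions with the same initial value. So path-by-path uniqueness fails for \eqref{DS}, for any notion of solution that contains the classical solutions and is stable under uniform limits.
\end{Remark}

\section{Existence of the stochastic flow}\label{sec_yes}

Here $\O=\T^1$ and $\varrho\equiv1$, and Hypothesis \ref{H2}\ref{weak} holds. If $j=\infty$, we replace it by an integer $j>(m+1)/2$, for which \eqref{jet} remains true. Fix $\alpha\in(0,1/2)$ with
\begin{equation}\label{alpha}
(m-1)(1-\alpha)\leq j-1.
\end{equation}
The arguments of this section are pathwise. Constants may depend on $M$ and on local H\"older norms of $\phi$, but not on the initial data. We consider classical solutions of \eqref{DS} with $0<w\leq M$. We work on an interval $(0,T_0]$, $T_0\leq1$, on which $A(t,\cdot)$ and $B(t,\cdot)$ are sufficiently close to $1$ in $C^1([0,M])$, in terms of $m$ and $M$.

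\begin{lem}\label{reg}
For $t\in(0,T_0]$ we have $q_x^2+q|q_{xx}|+|q_t|\leq C/t$.
\end{lem}

\begin{proof}
Let $k=\min(1,m-1)$, and apply Lemma \ref{touch} with $G=Kt^{-1/2}(2M^k-w^k)$. Then $Z>0$ for small $t$. Also $S_w\leq-\frac k2Kt^{-1/2}w^{k-1}$, and $w^{k-1}/w^{m-2}\geq M^{k-m+1}$. At a first zero of $Z$, the right-hand side of \eqref{Z} would be at least $G\,(cK^2-\frac12)/t$. This is positive for large $K$, while the left-hand side is nonpositive. Together with the reflected bound, this gives $q_x^2\leq C/t$.

Fix $(t_1,x_1)$, put $q_1=q(t_1,x_1)$, and let
\[
\hat q(t,x)=q_1^{-1}q\big(t_1+q_1t_1t,\ x_1+q_1\sqrt{t_1}\,x\big).
\]
This function solves an equation of the form \eqref{q}. By the gradient bound and Lemma \ref{time}, on a cylinder $[-c,0]\times[-c,c]$ of fixed size it takes values in $[1/2,2]$, is Lipschitz in $x$ and is $\frac12$-H\"older in $t$, with uniform constants. There the equation is uniformly parabolic, its leading coefficient is H\"older continuous, and the term $B\hat q_x^2$ is bounded. Interior $W^{2,p}$ estimates give a H\"older bound on $\hat q_x$, and Schauder estimates then give $|\hat q_{xx}(0,0)|\leq C$ (see \cite[Chapter IV]{LSU}). This is the bound on $q|q_{xx}|$. The bound on $q_t$ follows from \eqref{q}.
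\end{proof}

\begin{prop}\label{local}
For smooth $0<z,\tilde z\leq M$ we have $\|u^z(t)-u^{\tilde z}(t)\|_{L^1}\leq C\|z-\tilde z\|_{L^1}$ on $[0,T_0]$.
\end{prop}

\begin{proof}
By comparing both data with smooth approximations of $z\vee\tilde z$ from above, we may assume $z\leq\tilde z$. Let $w$ solve \eqref{DS} with datum $z+r(\tilde z-z)$, $r\in[0,1]$, and put $v=\partial_rw\geq0$. It suffices to prove $\int v(t)\,dx\leq C\int v(0)\,dx$. Differentiating \eqref{DS} gives
\begin{equation}\label{lin}
\phi'v_t+\phi''v\,w_t=\big(b(u)\phi'v\big)_{xx},
\end{equation}
where the derivatives of $\phi_t$ are evaluated at $w$.

By \eqref{jet}, $\phi_t'(w)=\phi_t'(0)\big(1+w^{j-1}\Xi(t,w)\big)$, where $t\mapsto\Xi(t,\cdot)$ is $\alpha$-H\"older continuous with values in $C^2([0,M])$. We average $\Xi$ over the time scale $\vartheta=t\,w^{m-1}$ on which the solution varies at height $w$. With a smooth probability density $\eta$ supported in $(0,1)$, set
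\[
\bar\Xi(t,w)=\int\Xi(t+\vartheta s,w)\,\eta(s)\,ds,\qquad \Upsilon=1+w^{j-1}\bar\Xi,\qquad\psi=\frac\Upsilon{\phi'}=\frac1{\phi_t'(0)}+w^{j-1}\frac{\bar\Xi-\Xi}{\phi'}.
\]
The weight $\Upsilon$ is a time average of $\phi'(w)/\phi'(0)$, so $c\leq\Upsilon\leq C$. The usual mollifier estimates give $|\bar\Xi_t|\leq C\vartheta^{\alpha-1}$ and $|(w\partial_w)^k(\bar\Xi-\Xi)|\leq C\vartheta^\alpha$ for $k\leq2$. Hence
\[
|\Upsilon_t|\leq Cw^{j-1}\vartheta^{\alpha-1},\qquad w|\psi_w|+w^2|\psi_{ww}|\leq Cw^{j-1}\vartheta^\alpha.
\]
On the other hand, Lemma \ref{reg} gives
\[
\frac{|w_t|}w+b(u)\Big(\frac{|w_{xx}|}w+\frac{w_x^2}{w^2}\Big)\leq\frac C\vartheta.
\]
Let $I(t)=\int v\,\Upsilon(t,w)\,dx$. Use \eqref{lin}, the identity $\Upsilon_w-\psi\phi''=\phi'\psi_w$ and two integrations by parts. We obtain
\[
I'=\int v\Big[\Upsilon_t+\phi'\psi_ww_t+b(u)\phi'\big(\psi_ww_{xx}+\psi_{ww}w_x^2\big)\Big]dx\leq C\int v\,w^{j-1}\vartheta^{\alpha-1}dx.
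\]
By \eqref{alpha}, the right-hand side is at most $Ct^{\alpha-1}I$. Gronwall's lemma completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm_yes}}

Choose a version of $\phi$ that is a perfect cocycle \cite{AS}. For smooth positive $z$, let $\varphi(t,\omega)z=\phi_t(w(t))$, where $w$ solves \eqref{DS}. Put $\phi_{s,t}=\phi_t\circ\phi_s^{-1}$. The function $\phi_s(w(t))$, $t\geq s$, solves \eqref{DS} with $\phi_t$ replaced by $\phi_{s,t}$. By uniqueness of classical solutions, $\varphi$ has the cocycle property on smooth positive data.

If $z\leq M$, then $\varphi(t)z\leq M':=\sup_{s\leq T}\phi_s(M)$ for $t\leq T$. By uniform continuity, we can split $[0,T]$ into finitely many intervals on which the coefficients $A,B$ built from $\phi_{s,t}$, with $s$ the left endpoint, are as close to $1$ in $C^1([0,M'])$ as required. This partition depends only on $(\omega,T,M)$. The maps $\phi_{s,t}$ also satisfy \eqref{jet}. Applying Proposition \ref{local} on each interval, we obtain \eqref{lip} for smooth positive data.

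Every $z\in L^\infty_+$ is an $L^1$ limit of uniformly bounded smooth positive functions. So $\varphi(t,\omega)$ extends uniquely to $L^\infty_+$, and both \eqref{lip} and the cocycle property pass to the limit. Classical solutions are entropy solutions by It\^o's formula. By \eqref{contr}, $\varphi(\cdot)z$ is therefore the entropy solution for every $z\in L^\infty_+$. \qed

\appendix

\section{Proof of Lemma \ref{touch}}\label{app}

Regard $\mathsf a$, $B$ and $G$ as functions of $q$ instead of $w$, so that $S=\mathsf aG_q+BG$. Then
\[
Z_x=q_{xx}+G_qq_x+G_x,\qquad Z_{xx}=q_{xxx}+G_{qq}q_x^2+G_qq_{xx}+G_{xx}.
\]
Differentiating \eqref{q} in $x$, we find
\[
Z_t-\varrho\,\mathsf aZ_{xx}=G_t+\varrho\big[(\mathsf a_q+2B)q_xq_{xx}+B_qq_x^3+(BG_q-\mathsf aG_{qq})q_x^2-\mathsf aG_{xx}\big]+\varrho'\big[\mathsf aq_{xx}+Bq_x^2\big].
\]
Where $Z=Z_x=0$ we have $q_x=-G$ and $q_{xx}=GG_q-G_x$. The first bracket becomes
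\[
-G^2\big(\mathsf aG_{qq}+\mathsf a_qG_q+BG_q+B_qG\big)+(\mathsf a_q+2B)GG_x-\mathsf aG_{xx},
\]
and the expression in the first parentheses is $S_q$. The second bracket becomes $GS-\mathsf aG_x$. Since $dq/dw=mw^{m-2}$ and $\mathsf a_q=(m-1)A+wA_w$, this is \eqref{Z}. \qed

\begin{thebibliography}{99}
\small

\bibitem{AS} L. Arnold, M. Scheutzow, \emph{Perfect cocycles through stochastic differential equations}, Probab. Theory Related Fields 101 (1995), 65--88.

\bibitem{Ar} D. G. Aronson, \emph{Regularity properties of flows through porous media}, SIAM J. Appl. Math. 17 (1969), 461--467.

\bibitem{BR} V. Barbu, M. R\"ockner, \emph{On a random scaled porous media equation}, J. Differential Equations 251 (2011), 2494--2514.

\bibitem{BGLR} W.-J. Beyn, B. Gess, P. Lescot, M. R\"ockner, \emph{The global random attractor for a class of stochastic porous media equations}, Comm. Partial Differential Equations 36 (2011), 446--469.

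\bibitem{DGG} K. Dareiotis, M. Gerencs\'er, B. Gess, \emph{Entropy solutions for stochastic porous media equations}, J. Differential Equations 266 (2019), 3732--3763.

\bibitem{DGT} K. Dareiotis, B. Gess, P. Tsatsoulis, \emph{Ergodicity for stochastic porous media equations with multiplicative noise}, SIAM J. Math. Anal. 52 (2020), 4524--4564.

\bibitem{DHV} A. Debussche, M. Hofmanov\'a, J. Vovelle, \emph{Degenerate parabolic stochastic partial differential equations: quasilinear case}, Ann. Probab. 44 (2016), 1916--1955.

\bibitem{DV} A. Debussche, J. Vovelle, \emph{Invariant measure of scalar first-order conservation laws with stochastic forcing}, Probab. Theory Related Fields 163 (2015), 575--611.

\bibitem{Do} H. Doss, \emph{Liens entre \'equations diff\'erentielles stochastiques et ordinaires}, Ann. Inst. H. Poincar\'e Sect. B 13 (1977), 99--125.

\bibitem{FG1} B. Fehrman, B. Gess, \emph{Well-posedness of nonlinear diffusion equations with nonlinear, conservative noise}, Arch. Ration. Mech. Anal. 233 (2019), 249--322.

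\bibitem{FG2} B. Fehrman, B. Gess, \emph{Path-by-path well-posedness of nonlinear diffusion equations with multiplicative noise}, J. Math. Pures Appl. 148 (2021), 221--266.

\bibitem{Fl} F. Flandoli, \emph{Regularity Theory and Stochastic Flows for Parabolic SPDEs}, Gordon and Breach, 1995.

\bibitem{Ge} B. Gess, \emph{Random attractors for stochastic porous media equations perturbed by space-time linear multiplicative noise}, Ann. Probab. 42 (2014), 818--864.

\bibitem{GH} B. Gess, M. Hofmanov\'a, \emph{Well-posedness and regularity for quasilinear degenerate parabolic-hyperbolic SPDE}, Ann. Probab. 46 (2018), 2495--2544.

\bibitem{GS} B. Gess, P. E. Souganidis, \emph{Stochastic non-isotropic degenerate parabolic-hyperbolic equations}, Stochastic Process. Appl. 127 (2017), 2961--3004.

\bibitem{Ku} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge University Press, 1990.

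\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, American Mathematical Society, 1968.

\bibitem{Mo} S.-E. A. Mohammed, \emph{Nonlinear flows of stochastic linear delay equations}, Stochastics 17 (1986), 207--213.

\bibitem{MZZ} S.-E. A. Mohammed, T. Zhang, H. Zhao, \emph{The stable manifold theorem for semilinear stochastic evolution equations and stochastic partial differential equations}, Mem. Amer. Math. Soc. 196 (2008).

\bibitem{Sk} A. V. Skorohod, \emph{Random Linear Operators}, Reidel, 1984.

\bibitem{Su} H. J. Sussmann, \emph{On the gap between deterministic and stochastic ordinary differential equations}, Ann. Probab. 6 (1978), 19--41.

\bibitem{Va} J. L. V\'azquez, \emph{The Porous Medium Equation: Mathematical Theory}, Oxford University Press, 2007.

\bibitem{Xie} M. Xie, \emph{Well-posedness and invariant measure for quasilinear parabolic SPDE on a bounded domain}, arXiv preprint, 2023.

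\end{thebibliography}

\end{document}
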